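\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\To}{\longrightarrow}

\begin{document}

\title[Galois Groups of Higher Local Fields and Places]
{Homomorphisms from Galois Groups of Higher Local Fields
and the Birational Section Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a higher local field of mixed characteristic and dimension
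at least 2, or any complete discrete valuation field of mixed
characteristic with imperfect residue field. For an arbitrary field
$F$, we give a necessary and sufficient condition for a homomorphism of
absolute Galois groups $\Gamma_K\to\Gamma_F$ to be induced by a
non-constant place from $F$ to $K$. Every injective homomorphism
satisfies it. This determines all fields with the same absolute Galois
group as $K$, and proves the birational section conjecture over $K$ in
all dimensions. The main theorems also hold for maximal pro-$p$
quotients. The place is constructed from logarithmic derivatives on
Milnor $K$-groups in the cyclotomic tower.
\end{abstract}
\maketitle

\section*{Introduction}

In all that follows $p$ is a prime number, possibly 2, and $K$ is a
complete discrete valuation field of characteristic 0 whose residue
field $k$ is an \emph{imperfect} field of characteristic $p$. The main
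examples are the $N$-dimensional local fields of characteristic 0 with
$N\geqslant 2$ and first residue field of characteristic $p$, such as
$\Q_p\{\{t\}\}$. We do not require $[k:k^p]$ to be finite. The absolute
Galois group of a field $F$ is denoted by $\Gamma_F$, and homomorphisms
of profinite groups are continuous.

Abrashkin and Jenni \cite{AJ} compute the Hilbert symbol of a higher
local field by following its Milnor $K$-groups up a deeply ramified
tower and applying $d_{\log}$ in the limit. Their formula expresses
Galois-theoretic data through the differential calculus of the field.
We use this relation in the opposite direction, to recover addition
and multiplication from Galois-theoretic data. The statement of the
result involves the following objects.

$\bullet$\ \emph{The groups $G$ and $G'$.}
\newline
A Galois extension $\wt F/F$ is \emph{$p$-closed} if
$\mathrm{char}\,F\ne p$, the field $\wt F$ contains a primitive $p$-th
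root of unity, and every element of $\wt F$ is a $p$-th power in
$\wt F$. In characteristic $\ne p$ the separable closure is $p$-closed.
So is the maximal $p$-extension $F(p)$, if $F$ contains a primitive
$p$-th root of unity. Fix a $p$-closed extension $\wt K/K$ and a
$p$-closed extension $\wt F/F$ of an \emph{arbitrary} field $F$. Set
$G=\Gal(\wt K/K)$ and $G'=\Gal(\wt F/F)$. Their $p$-adic cyclotomic
characters are denoted by $\chi$ and $\chi'$.

$\bullet$\ \emph{The geometric subgroup $\Delta\subset G$.}
\newline
The field $k_c=\bigcap_n k^{p^n}$ is perfect, and its ring of Witt
vectors $W(k_c)$ is canonically a subring of $K$. An element of $\wt K$
is a \emph{constant} if it is algebraic over $W(k_c)[1/p]$. Let $\Delta$
be the subgroup of $G$ fixing all constants. For a higher local field
the constants are the elements algebraic over $\Q_p$. If, in addition,
$G=\Gamma_K$, then $\Delta$ is the kernel of
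$\Gamma_K\to\Gamma_{\Q_p}$.

$\bullet$\ \emph{Places $\varphi:\wt F\To\wt K\cup\{\infty\}$.}
\newline
Such a place \emph{induces} a homomorphism $\sigma:G\To G'$ if
$$\varphi(\sigma(g)x)=g\,\varphi(x)\qquad
\text{for all } g\in G,\ x\in\wt F.$$
It then maps $F$ to $K\cup\{\infty\}$. We call $\varphi$
\emph{non-constant} if one of its finite values is not a constant.
Field embeddings $\wt F\to\wt K$ are examples of places.

Our main results are the following two theorems.

\begin{Thm}\label{T0.1}
For a homomorphism $\sigma:G\To G'$ the following conditions are
equivalent:

{\rm a)} $\sigma$ is induced by a non-constant place
$\varphi:\wt F\To\wt K\cup\{\infty\}$;

{\rm b)} $\chi'\circ\sigma=\chi$, and the Sylow $p$-subgroups of
$\sigma(\Delta)$ are not abelian.
\newline
If they hold, then $\varphi$ is the only place which induces $\sigma$.
\end{Thm}

\begin{Thm}\label{T0.2}
Every injective homomorphism $\sigma:G\To G'$ is induced by a unique
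place $\wt F\To\wt K\cup\{\infty\}$. This place is non-constant.
\end{Thm}

No valuation on $F$ is given in these theorems, and no ramification
filtration appears. Theorem \ref{T0.2} allows us to list all fields
which share their Galois group with $K$.

\begin{Cor}\label{C0.3}
A field $F$ satisfies $\Gamma_F\simeq\Gamma_K$ if and only if it has a
henselian valuation, possibly trivial, whose value group is divisible
and whose residue field is isomorphic to a dense, relatively
algebraically closed subfield of $K$.
\end{Cor}

It also gives the birational section conjecture over $K$.

\begin{Cor}\label{C0.4}
Let $X$ be a proper geometrically integral variety over $K$ with
function field $F$, and let $s$ be a section of $\Gamma_F\To\Gamma_K$.
Among the valuations of $\bar F$ which are trivial on $\bar K$ and have
residue field $\bar K$, exactly one is fixed by $s(\Gamma_K)$. Its
centre on $X$ is a $K$-rational point. In particular, if $X$ is a smooth
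curve then $s$ lies over a unique point of $X(K)$.

If $K$ contains a primitive $p$-th root of unity, the same is true with
$F(p)$ and $K(p)$ in place of $\bar F$ and $\bar K$, and with the
maximal pro-$p$ quotients in place of $\Gamma_F$ and $\Gamma_K$.
\end{Cor}

When the target is itself a local field, we obtain a Hom-form of the
local Grothendieck conjecture.

\begin{Cor}\label{C0.5}
Let $F$ be a complete discrete valuation field of mixed characteristic.
Suppose that $\sigma:\Gamma_K\To\Gamma_F$ is injective or satisfies
condition {\rm b)} of Theorem {\rm\ref{T0.1}}. Then $\sigma$ is induced
by a unique embedding $\bar F\to\bar K$. This embedding maps $F$
continuously into $K$, and onto $K$ if $\sigma$ is bijective.
\end{Cor}

For finite extensions of $\Q_p$, the counterpart of Corollary
\ref{C0.3} is the Galois characterisation of $p$-adically closed
fields. It was proved by Efrat \cite{Ef1} for $p\ne 2$ and by
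Koenigsmann \cite{Ko1} in general, after work of Neukirch and Pop; see
\cite{GKS} for a recent account. There the conclusion is necessarily
weaker, because a finite extension of $\Q_p$ is not determined by its
Galois group \cite{JR}. Efrat and Fesenko \cite{EF, Ef2} studied the
question in characteristic $p$ and for higher local fields. Over finite
extensions of $\Q_p$ the birational section conjecture is due to
Koenigsmann \cite{Ko2}, who deduced it from the Galois
characterisation. Pop \cite{Po} obtained a $\Z/p$-metabelian form, and
Stix \cite{St} treated varieties of higher dimension.

Earlier criteria for a homomorphism of local Galois groups to come
from the fields assume that both fields are local and that additional
structure is preserved. Mochizuki \cite{Mo1} treated isomorphisms which
respect the ramification filtration. Abrashkin \cite{Ab} proved such a
theorem for higher local fields with $p\geqslant 3$, using his
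ramification filtration and a topological condition. For perfect
residue fields, Mochizuki \cite[\S3]{Mo3} and Murotani \cite{Mu2} gave
criteria of Hodge--Tate type for more general homomorphisms. Murotani
\cite{Mu1} also recovered various invariants of a higher local field
from its Galois group alone.

The idea of the proof is simple. For a derivation $\partial$ one has
\begin{equation}\label{E0.1}
\frac{\partial(1-x)}{1-x}=\frac{x}{x-1}\cdot\frac{\partial x}{x},
\end{equation}
so $x$ can be read off from the logarithmic derivatives of $x$ and
$1-x$, if $\partial x\ne 0$. These depend only on Kummer classes, which
can be pulled back along $\sigma$. This produces a candidate for
$\varphi(x)$. With \emph{two} independent derivations, the Steinberg
relation forces the candidate to be multiplicative and additive. The
first derivation exists because $k$ is imperfect. The second is
differentiation with respect to a $p^n$-th root of unity. It is defined
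only modulo a power of $p$, and becomes a true derivation in the limit
$n\to\infty$.

Several ingredients have predecessors. Differentiation with respect to
a root of unity is familiar from the reciprocity laws of Iwasawa and
Sen. The usefulness in anabelian geometry of $p$-adic fields with
imperfect residue field was shown by Mochizuki \cite{Mo2}.
Reconstruction of function fields from Milnor $K$-theory by
differential arguments appears in \cite{BT, CP, OA}; in particular,
\cite{OA} uses the determinant of two logarithmic derivatives to
restrict the pairs with vanishing symbol. The identity behind Lemma
\ref{L2.1} is the one in Abel's five-term relation. Lemma \ref{L2.3}
uses a step from the theory of rigid elements \cite{Wa, AEJ}, and
Proposition \ref{P1.4} uses the lifting property of the cyclotomic
character studied in \cite{La, EQ}.

The paper is arranged in five sections. Section \ref{S1} deals with
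derivations, constants and the cyclotomic character. Section \ref{S2}
is purely algebraic and constructs a place from the Steinberg relation.
In Section \ref{S3} we define the two logarithmic derivatives in the
cyclotomic tower. Theorems \ref{T0.1} and \ref{T0.2} are proved in
Section \ref{S4}, and the corollaries in Section \ref{S5}.

\section{Preliminaries}\label{S1}

\subsection{Kummer groups}\label{S1.1}

The letters $L$ and $M$ denote finite extensions of $K$ in $\wt K$. We
write $G_L=\Gal(\wt K/L)$, and $O_L$, $U_L$, $k_L$ for the valuation
ring, the group of principal units and the residue field of $L$. The
field $k_L$ is again imperfect. The absolute value of $K$ is extended
to $\wt K$. Fix primitive $p^n$-th roots of unity $\zeta_n\in\wt K$
with $\zeta_{n+1}^p=\zeta_n$, and set $L_n=L(\zeta_n)$.

For a multiplicative abelian group $A$ let
$\wh A=\varprojlim A/A^{p^n}$. Since $\wt K$ is $p$-closed, Kummer
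theory gives
$$L^*/L^{*p^n}=H^1(G_L,\mu_{p^n}),\qquad
\wh{L^*}=H^1(G_L,\Z_p(1)).$$
The same holds for every $p$-closed extension. On a closed subgroup of
$G_L$ which fixes all $\zeta_n$, the class of $b\in\wh{L^*}$ restricts
to a homomorphism into $\Z_p(1)$. We call it the \emph{Kummer
character} of $b$.

The group $U_L$ is $p$-adically complete and $k_L^*$ has no
$p$-torsion. Hence $\wh{k_L^*}$ is torsion-free and there is an exact
sequence
\begin{equation}\label{E1.1}
1\To U_L\To\wh{O_L^*}\To\wh{k_L^*}\To 1.
\end{equation}

\subsection{Derivations}\label{S1.2}

A \emph{derivation} of a complete field or ring will mean a continuous
derivation into itself. A derivation $\partial$ of $K$ extends uniquely
to the algebraic closure, where it commutes with $\Gamma_K$. It is
$\Q_p$-linear and continuous on each $L$, so $|\partial x|/|x|$ is
bounded on $L^*$. Therefore $x\mapsto\partial x/x$ extends by
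continuity to a homomorphism
$$\partial_{\log}:\wh{L^*}\To L.$$
Every derivation of $L$ is an $L$-linear combination of derivations
extended from $K$, as one sees by choosing a $K$-basis of $L$.

The ring $O_L$ contains a Cohen ring $C$, that is, a complete discrete
valuation ring with uniformiser $p$ and residue field $k_L$. The
extension $L/C[1/p]$ is finite and totally ramified, cf.\
\cite[\S29]{Ma}. Suppose that $t\in C$ has residue outside $k_L^p$.
Then there is a derivation $D$ of $C$ such that
\begin{equation}\label{E1.2}
Dt=1,\qquad D^r(C)\subset r!\,C\quad\text{for all }r\geqslant 1.
\end{equation}
Indeed, include $t$ in a family $(t_i)$ lifting a $p$-basis of $k_L$.
Then $C$ is formally \'etale over $\Z_p[(t_i)]$ for the $p$-adic
topology. So there is a unique homomorphism $C\to C[[T]]$ which is the
identity modulo $T$, sends $t$ to $t+T$ and fixes the other $t_i$. If
$D$ is its coefficient of $T$, then its coefficient of $T^r$ is
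$D^r/r!$. In particular, $K$ has a non-zero derivation.

\subsection{Constants}\label{S1.3}

\begin{Lem}\label{L1.1}
Let $C$ be a Cohen ring of $L$ and $b\in\wh{C^*}$. If $D_{\log}b=0$ for
all derivations $D$ of $C$, then $b$ has trivial image in $\wh{k_L^*}$.
\end{Lem}

\begin{proof}
Otherwise there is an $n\geqslant 0$ such that
$b\equiv t^{p^n}u$ modulo $p^{n+1}$-th powers, where $u\in 1+pC$ and
the residue of $t\in C^*$ is not a $p$-th power. Take $D$ as in
\eqref{E1.2} and set $y=\log u\in C$. Then
$$p^nt^{-1}+Dy\equiv 0\ \mathrm{mod}\,p^{n+1}C.$$
Apply $D^{r-1}/(r-1)!$ with $r=p^{n+1}$. The first term becomes
$\pm p^nt^{-r}$, and the second becomes $r\,(D^ry/r!)\in p^{n+1}C$.
This is a contradiction.
\end{proof}

\begin{Prop}\label{P1.2}
{\rm a)} An element of $\wt K$ is a constant if and only if it is
killed by all derivations of $K$.

{\rm b)} Let $b\in\wh{L^*}$. Then $\partial_{\log}b=0$ for all
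derivations $\partial$ of $K$ if and only if the Kummer character of
$b$ on $\Delta\cap G_L$ is trivial.
\end{Prop}

\begin{proof}
a) The Teichm\"uller representatives of $k_c^*$ are infinitely
$p$-divisible, so all derivations kill them. Hence they kill $W(k_c)$
and all constants.

Conversely, suppose that $x$ is killed by all derivations of $K$, and
let $C$ be a Cohen ring of $K$. Derivations of $C$ extend to $K$, so
they kill the coefficients of the minimal polynomial of $x$ over
$C[1/p]$. By Lemma \ref{L1.1}, an element of $C$ killed by all
derivations has residue in $k_c$. Subtracting the Teichm\"uller
representative, dividing by $p$ and repeating, we see that it belongs
to $W(k_c)$. So $x$ is a constant.

b) Suppose that all $\partial_{\log}b$ vanish. Let $C$ be a Cohen ring
of $L$ and $e=[L:C[1/p]]$. Write $b^e=p^ab_1$ with $a\in\Z_p$ and
$b_1\in\wh{O_L^*}$, and let $b_2\in\wh{C^*}$ be the norm of $b_1$. For
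any derivation $D$ of $C$ we have $D_{\log}b_2=\Tr(D_{\log}b_1)=0$. The
elements $b_2$ and $b_1^e$ have the same image in the torsion-free
group $\wh{k_L^*}$. So Lemma \ref{L1.1} and \eqref{E1.1} give
$b_1\in U_L$, and $b_1$ is a constant by a). The $p$-power roots of $p$
and $b_1$ are constants too. Thus the Kummer character of $b^e$, and
hence of $b$, is trivial on $\Delta\cap G_L$.

Conversely, let $L_c$ and $\wt K_c$ be the fields of constants in $L$
and $\wt K$. If the character is trivial, then $b$ is inflated from
$G_L/(\Delta\cap G_L)=\Gal(\wt K_c/L_c)$. The extension $\wt K_c/L_c$
is $p$-closed. So $b$ comes from $\wh{L_c^*}$ and is killed by all
$\partial_{\log}$.
\end{proof}

\subsection{The cyclotomic character}\label{S1.4}

\begin{Lem}\label{L1.3}
Suppose that $\zeta_1\in L$ and $0\ne\psi\in H^1(G_L,\F_p)$. Then there
is an $\eta\in H^1(G_L,\F_p)$ such that $\psi\cup\eta$ has non-zero
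image in $H^2(\Gamma_L,\F_p)$.
\end{Lem}

\begin{proof}
Let $M/L$ be the cyclic extension defined by $\psi$. By
\cite[Ch.~XIV, \S1]{Se}, it is enough to find an element of $L^*$ which
is not a norm from $M$. If $e(M/L)=1$, take a uniformiser. If
$e(M/L)=p$, the norm of a unit has residue in $k_L^p$, so we can take a
unit with residue outside $k_L^p$.
\end{proof}

\begin{Prop}\label{P1.4}
If $\sigma:G\To G'$ is injective, then $\chi'\circ\sigma=\chi$ on an
open subgroup of $G$.
\end{Prop}

\begin{proof}
Set $\theta=\chi'\circ\sigma$ and choose $L$ such that
$\theta\equiv\chi\equiv 1\ \mathrm{mod}\,p$ on $G_L$. By Kummer theory,
every 1-cocycle of $G_L$ with values in $\Z/p^n(\chi)$ lifts to a
cocycle with values in $\Z/p^{n+1}(\chi)$. The same is true for
$\theta$, because $\sigma$ identifies $G_L$ with the Galois group of
$\wt F$ over a subfield.

Suppose that $\theta\ne\chi$ on $G_L$. For some $n\geqslant 1$ we have
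$\theta\equiv\chi(1+p^n\psi)\ \mathrm{mod}\,p^{n+1}$ with
$0\ne\psi\in H^1(G_L,\F_p)$. Let $\eta\in H^1(G_L,\F_p)$. Lift it to a
cocycle with values in $\Z/p^n(\chi)=\Z/p^n(\theta)$, and lift this
cocycle further to cocycles $c_\chi$ and $c_\theta$ modulo $p^{n+1}$.
Then $c_\chi-c_\theta=p^nf$ for a continuous map $f:G_L\to\F_p$.
Subtracting the two cocycle relations gives
$$f(gh)=f(g)+f(h)-\psi(g)\eta(h).$$
So $\psi\cup\eta=0$ for all $\eta$, contrary to Lemma \ref{L1.3}.
\end{proof}

\section{The Steinberg relation and places}\label{S2}

In this section $\cF$ and $\cK$ are fields, $\mathrm{char}\,\cK=0$, and
$\omega:\cF^*\To\cK^2$ is a homomorphism to the additive group such
that
\begin{equation}\label{E2.1}
\omega(x)\text{ and }\omega(1-x)\text{ are linearly dependent for all }
x\ne 0,1.
\end{equation}
Note that $\omega(-1)=0$. We call $x,y\in\cF^*$ \emph{independent} if
$\omega(x)$ and $\omega(y)$ are linearly independent over $\cK$.

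\subsection{The function $\pi$}\label{S2.1}

If $\omega(x)\ne 0$, we follow \eqref{E0.1} and define $\nu(x)\in\cK$
and $\pi(x)\in\cK\cup\{\infty\}$ by
$$\omega(1-x)=\nu(x)\omega(x),\qquad
\pi(x)=\frac{\nu(x)}{\nu(x)-1}.$$
Thus $\pi(x)\ne 1$ and $\nu(x)=\pi(x)/(\pi(x)-1)$. The value $\pi(x)$
is 0 exactly when $\omega(1-x)=0$, and is $\infty$ exactly when
$\omega(1-x)=\omega(x)$.

\begin{definition}
An element $x\in\cF^*$ is \emph{regular} if $\omega(x)\ne 0$ and
$\pi(x)\ne 0,\infty$.
\end{definition}

We have $\nu(1/x)=1-\nu(x)$, and $\nu(1-x)=1/\nu(x)$ if $\nu(x)\ne 0$.
Therefore
\begin{equation}\label{E2.2}
\pi(1/x)=1/\pi(x),\qquad
\pi(1-x)=1-\pi(x)\ \text{ if }\omega(1-x)\ne 0.
\end{equation}
If $\omega(a)\ne\omega(b)$, then writing $a-b=a(1-b/a)$ gives
\begin{equation}\label{E2.3}
\omega(a-b)=\omega(a)+\nu(b/a)\bigl(\omega(b)-\omega(a)\bigr).
\end{equation}

\begin{Lem}\label{L2.1}
If $x,y$ are independent and $\{\pi(x),\pi(y)\}\ne\{0,\infty\}$, then
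$\pi(xy)=\pi(x)\pi(y)$.
\end{Lem}

\begin{proof}
Set $a=\nu(x)$, $b=\nu(y)$, $c=\nu(xy)$ and $u=(1-x)/(1-xy)$. Then
$1-u=x(1-y)/(1-xy)$, so
$$\omega(u)=(a-c)\omega(x)-c\,\omega(y),\qquad
\omega(1-u)=(1-c)\omega(x)+(b-c)\omega(y).$$
By \eqref{E2.1}, $(a-c)(b-c)+c(1-c)=0$. This can be rewritten as
$$ab\,(c-1)=(a-1)(b-1)\,c.$$
By assumption $ab$ and $(a-1)(b-1)$ are not both zero. Hence
$(c:c-1)=(ab:(a-1)(b-1))$ on the projective line, which is the
assertion.
\end{proof}

\subsection{Extension to a place}\label{S2.2}

\begin{Prop}\label{P2.2}
Suppose that there are two independent regular elements $z,t$. Then
$\pi$ extends to a place $\Pi:\cF\To\cK\cup\{\infty\}$.
\end{Prop}

\begin{proof}
\emph{Definition of $\Pi$.} The group $\Lambda$ generated by $z$ and
$t$ is free abelian of rank 2, and $\omega$ is injective on it. Let
$\rho:\Lambda\to\cK^*$ be the homomorphism with $\rho(z)=\pi(z)$ and
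$\rho(t)=\pi(t)$. Then $\pi(u)=\rho(u)$ for $1\ne u\in\Lambda$. Indeed,
multiplying repeatedly by $z^{\pm 1}$ or $t^{\pm 1}$ and using Lemma
\ref{L2.1}, we get this first for $u=z^it$, then for $u=z^it^j$ with
$i\ne 0$, and finally for $u=t^j=z^{-1}\cdot zt^j$.

We claim that
\begin{equation}\label{E2.4}
\pi(uy)=\rho(u)\pi(y)\quad\text{if }u\in\Lambda,\
\omega(y)\ne 0,\ \omega(uy)\ne 0.
\end{equation}
If $u$ and $y$ are independent, this is Lemma \ref{L2.1}. Otherwise
choose $v\in\{z,t\}$ independent of $y$. The pairs $v,uy$ and $vu,y$
are both independent, so $\rho(v)\pi(uy)=\pi(vuy)=\rho(vu)\pi(y)$. This
proves \eqref{E2.4}.

For $y\in\cF^*$ we may therefore set $\Pi(y)=\pi(uy)/\rho(u)$, where
$u\in\Lambda$ is any element with $\omega(uy)\ne 0$. Set also
$\Pi(0)=0$. Then $\Pi$ extends $\pi$, and we have $\Pi(1)=1$ and
$\Pi(1/y)=1/\Pi(y)$.

\emph{Multiplicativity.} Given $y,y'\in\cF^*$, choose $u,u'\in\Lambda$
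such that $uy$ and $u'y'$ are independent. Lemma \ref{L2.1} gives
\begin{equation}\label{E2.5}
\Pi(yy')=\Pi(y)\Pi(y')\quad\text{unless }
\{\Pi(y),\Pi(y')\}=\{0,\infty\}.
\end{equation}

\emph{Additivity.} Let $y\ne 0,1$. By \eqref{E2.1} there is a
one-dimensional subspace $\ell\subset\cK^2$ containing $\omega(y)$ and
$\omega(1-y)$. If $\omega(a)\in\ell$ and $b$ is regular with
$\omega(b)\notin\ell$, then \eqref{E2.3} and \eqref{E2.5} give
\begin{equation}\label{E2.6}
\omega(a-b)\equiv\frac{\pi(b)}{\pi(b)-\Pi(a)}\,\omega(b)\quad
\mathrm{mod}\,\ell.
\end{equation}
Here the denominator is non-zero, and the fraction means 0 if
$\Pi(a)=\infty$.

Choose $x\in\{z,t\}$ with $\omega(x)\notin\ell$. By \eqref{E2.2},
$1-x$ is also regular, $\pi(1-x)=1-\pi(x)$, and
$\omega(1-x)=\nu(x)\omega(x)\notin\ell$. Apply \eqref{E2.6} to
$(a,b)=(1-y,x)$ and to $(a,b)=(y,1-x)$. The two differences $a-b$ agree
up to sign. Comparing the coefficients of $\omega(x)$, we obtain
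$$\frac{\pi(x)}{\pi(x)-\Pi(1-y)}=
\frac{1-\pi(x)}{1-\pi(x)-\Pi(y)}\cdot\frac{\pi(x)}{\pi(x)-1}=
\frac{\pi(x)}{\pi(x)-1+\Pi(y)}.$$
Hence $\Pi(1-y)=1-\Pi(y)$ in $\cK\cup\{\infty\}$. This also holds for
$y=0,1$.

Let $O=\Pi^{-1}(\cK)$. By \eqref{E2.5}, $O$ is closed under products,
and it contains $y$ or $1/y$ for every $y\in\cF^*$. If $b\in O$ is
non-zero and $a/b\in O$, then
$$\Pi(b-a)=\Pi(b)\bigl(1-\Pi(a/b)\bigr)=\Pi(b)-\Pi(a).$$
Taking $a=2$ and $b=1$, or using $\Pi(-1)^2=1$ and
$\Pi(1-y)=-\Pi(y)\bigl(1-\Pi(1/y)\bigr)$ with $y=z$, we can determine
$\Pi(-1)$. In the second form: $1-z=(-1)z(1-1/z)$, so \eqref{E2.5}
gives $1-\pi(z)=\Pi(-1)(\pi(z)-1)$, and $\Pi(-1)=-1$. It follows that
the displayed formula holds for all $a,b\in O$. So $O$ is a valuation
ring and $\Pi$ is a place.
\end{proof}

\subsection{Existence of a regular element}\label{S2.3}

The definitions above apply in particular to any homomorphism
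$\delta:\cF^*\To\cK$, if we regard $\cK$ as a line in $\cK^2$.
Condition \eqref{E2.1} is then automatic.

\begin{Lem}\label{L2.3}
Let $h$ and $g$ be automorphisms of $\cF$ and $\cK$ with
$\delta(hx)=g\delta(x)$ for all $x\in\cF^*$. Suppose that all orbits of
$h$ are finite and that $g$ moves some value of $\delta$. Then there is
a regular element for $\delta$.
\end{Lem}

\begin{proof}
Suppose not. Then $\nu$ takes only the values 0 and 1. By \eqref{E2.3},
$\delta(a-b)\in\{\delta(a),\delta(b)\}$ whenever
$\delta(a)\ne\delta(b)$. Set
$$P=\{u\in\cF^*\ |\ \delta(u)\ne 0,\ \delta(1-u)=0\}.$$
This set is stable under $h^{\pm 1}$. If $\delta(u)\ne 0$, then exactly
one of $u$ and $1/u$ lies in $P$, by \eqref{E2.2}.

If $u,v\in P$ and $\delta(uv)\ne 0$, then $uv\in P$. Indeed,
$1-uv=(1-u)-u(v-1)$ shows that $\delta(1-uv)\in\{0,\delta(u)\}$. On the
other hand $\delta(1-uv)\in\{0,\delta(uv)\}$, and
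$\delta(uv)\ne\delta(u)$.

Choose $x$ such that the $g$-orbit of $\delta(x)$ has length $r>1$.
Replace $x$ by the product of its distinct conjugates under $h^r$. This
multiplies $\delta(x)$ by a positive integer, and now $h^rx=x$. Set
$y_i=h^i(x)/x$, so that $\delta(y_i)\ne 0$ for $0<i<r$. Inverting $x$
if necessary, assume that $y_1\in P$. Since $y_{i+1}=y_i\,h^i(y_1)$,
induction gives $y_{r-1}\in P$. But $1/y_{r-1}=h^{-1}(y_1)$ also lies
in $P$, a contradiction.
\end{proof}

\section{Logarithmic derivatives in the cyclotomic tower}\label{S3}

\subsection{Two derivations}\label{S3.1}

\begin{definition}
The field $L$ is \emph{stable} if there is an $m\geqslant 1$ such that
$\zeta_m\in L$, $[L_n:L]=p^{n-m}$ for all $n\geqslant m$, and the
operators $R_n=p^{m-n}\Tr_{L_n/L}$ have norms bounded independently of
$n$.
\end{definition}

For any $L$, the field $L_m$ is stable for large $m$. We use the
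following estimate of Tate \cite[\S3.1]{Ta}. Let $E$ be a complete
discrete valuation field of characteristic 0 with perfect residue field
of characteristic $p$. If $E^{(r)}$ are the layers of a totally
ramified $\Z_p$-extension of $E$, then the operators
$p^{-r}\Tr_{E^{(r)}/E}$ are uniformly bounded.

Now embed $L$ isometrically in a complete discrete valuation field
$L^\sharp$ with perfect residue field, cf.\ \cite[Theorem 29.1]{Ma}.
For large $m$, the cyclotomic tower over $E=L^\sharp(\zeta_m)$ is a
totally ramified $\Z_p$-extension with $[E(\zeta_n):E]=p^{n-m}$. Then
$[L_n:L_m]=p^{n-m}$ as well, and the traces of the two towers agree on
$L_n$. So $L_m$ is stable.

For the rest of this section fix a stable $L$ and a derivation
$\partial$ of $K$. Let $n>m$. Any $x\in L_n$ is uniquely a sum
$x=\sum_j a_j\zeta_n^j$ with $0\leqslant j<p^{n-m}$ and $a_j\in L$. Set
$$\partial_0x=\sum_j j\,a_j\zeta_n^j,\qquad
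\partial_1x=\partial x=\sum_j\partial(a_j)\zeta_n^j.$$
The map $\partial_1$ is a derivation commuting with $G_L$. The map
$\partial_0$ is $L$-linear, kills $L$, and has these two properties
approximately.

\begin{Lem}\label{L3.1}
There is an integer $c\geqslant 0$ such that for all $n>m$, all
$x,y\in L_n$ and all $g\in G_L$,

{\rm a)} $|\partial_ix|\leqslant|p|^{-c}|x|$ for $i=0,1$;

{\rm b)} $|\partial_0(xy)-x\partial_0y-y\partial_0x|\leqslant
|p|^{n-c}|xy|$;

{\rm c)} $|\partial_0(gx)-\chi(g)\,g\partial_0x|\leqslant|p|^{n-c}|x|$.
\end{Lem}

\begin{proof}
The minimal polynomial of $\zeta_n$ over $L$ is
$T^{p^{n-m}}-\zeta_m$, so $a_j=R_n(x\zeta_n^{-j})$. Hence
$\max_j|a_j|\leqslant B|x|$ with $B$ independent of $n$. This gives a).
For every integer $i$ we have
$\partial_0(\zeta_n^i)-i\zeta_n^i\in p^{n-m}\Z\,\zeta_n^i$. Expanding
$xy$ and $gx$ in powers of $\zeta_n$, we obtain b) and c).
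\end{proof}

\subsection{Passage to the limit}\label{S3.2}

Fix a non-principal ultrafilter $\mathfrak U$ on the set of integers
$n>m$. Let $\cK$ be the ring of bounded sequences $(x_n)$ with
$x_n\in L_n$, modulo the ideal of sequences with
$\lim_{\mathfrak U}|x_n|=0$. This is a field, and it contains $L$ as
the set of constant sequences. It will play the part that the lift of
the field of norms plays in \cite{AJ}.

For $a=(a_n)\in\prod_nL_n^*$, Lemma \ref{L3.1}a) allows us to set
$$\lambda(a)=\bigl((\partial_0a_n/a_n)_n,\
(\partial_1a_n/a_n)_n\bigr)\in\cK^2.$$
For example, $\lambda((\zeta_n)_n)=(1,0)$.

\begin{Prop}\label{P3.2}
{\rm a)} $\lambda$ is a homomorphism, and $\lambda(a)$ depends only on
the classes of the $a_n$ in $L_n^*/L_n^{*p^n}$.

{\rm b)} If $\{a_n,b_n\}\in p^nK_2(L_n)$ for all $n$, then $\lambda(a)$
and $\lambda(b)$ are linearly dependent.

{\rm c)} If $\lambda(a)=0$, then $\lambda(ga)=0$ for all $g\in G_L$.
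\end{Prop}

\begin{proof}
Write $O=O_{L_n}$. By Lemma \ref{L3.1}, the maps
$l_i(x)=\partial_ix/x$ are homomorphisms from $L_n^*$ to
$p^{-c}O/p^{n-c}O$. This group is killed by $p^n$, which gives a).

The expression $l_0(x)l_1(y)-l_1(x)l_0(y)$ is bimultiplicative with
values in $p^{-2c}O/p^{n-2c}O$. It vanishes for $y=1-x$, because
$\partial_i(1-x)=-\partial_ix$. So it defines a homomorphism on
$K_2(L_n)/p^n$. Under the assumption of b), the determinant of
$\lambda(a)$ and $\lambda(b)$ is therefore represented by a sequence
tending to 0.

Part c) follows from Lemma \ref{L3.1}c) and the equivariance of
$\partial_1$.
\end{proof}

\section{Construction of the place}\label{S4}

\subsection{Pull-back of Kummer classes}\label{S4.1}

In Subsections \ref{S4.1} and \ref{S4.2}, $\sigma:G\To G'$ is a
homomorphism with $\chi'\circ\sigma=\chi$. Fix compatible primitive
$p^n$-th roots of unity $\zeta_n'\in\wt F$. We identify the modules of
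roots of unity for $G$ and $G'$ by $\zeta_n'\mapsto\zeta_n$.

Let $L'\subset\wt F$ be the fixed field of $\sigma(G_L)$. It may be
infinite over $F$. The union of all $L'$ is $\wt F$, and the field
attached to $L_n$ is $L_n'=L'(\zeta_n')$. Pull-back along $\sigma$
gives homomorphisms
$$L^{\prime*}/L^{\prime*p^n}=H^1(\sigma(G_L),\mu_{p^n})\To
H^1(G_L,\mu_{p^n})=L^*/L^{*p^n}.$$
We denote all of them, and their limit $L^{\prime*}\to\wh{L^*}$, by
$\alpha$. They are compatible with enlarging $L$, and
$\alpha(\sigma(g)x)=g\alpha(x)$.

\begin{Lem}\label{L4.1}
In $L_n^*/L_n^{*p^n}$ we have $\alpha(\zeta_n')=\zeta_n$. For any
$x\in L_n'$ with $x\ne 0,1$, the symbol $\{\alpha(x),\alpha(1-x)\}$
vanishes in $K_2(L_n)/p^n$.
\end{Lem}

\begin{proof}
The Kummer cocycle of $\zeta_n$ on $G_{L_n}$ is
$g\mapsto\zeta_n^{(\chi(g)-1)/p^n}$, and similarly for $\zeta_n'$. This
proves the first assertion.

Let $A=\mu_{p^n}^{\otimes 2}$. As $\wt F$ is $p$-closed,
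$H^1(\Gamma_{\wt F},A)=0$. So $H^2(\sigma(G_{L_n}),A)$ injects into
$H^2(\Gamma_{L_n'},A)$, where the cup product of $x$ and $1-x$
vanishes. Pulling back along $\sigma$ and inflating, we find that
$\alpha(x)\cup\alpha(1-x)=0$ in $H^2(\Gamma_{L_n},A)$. By the
Merkurjev--Suslin theorem \cite{MS}, this group is $K_2(L_n)/p^n$.
\end{proof}

For a derivation $\partial$ of $K$, define
$$\delta=\delta_\partial:\wt F^*\To\wt K,\qquad
\delta(x)=\partial_{\log}\alpha(x)\quad\text{for }x\in L^{\prime*}.$$
This homomorphism does not depend on the choice of $L$, maps
$L^{\prime*}$ to $L$, and satisfies $\delta(\sigma(g)x)=g\delta(x)$.

Suppose that $\psi$ is a place which induces $\sigma$. It maps $L'$ to
$L\cup\{\infty\}$. Since its residue characteristic is 0, there is a
$u\in\Z_p^*$ with $\psi(\zeta_n')=\zeta_n^u$ for all $n$. Let $x\in L'$
and $\psi(x)\ne 0,\infty$. Applying $\psi$ to $\sigma(g)\xi/\xi$, where
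$\xi^{p^n}=x$ and $g\in G_L$, we obtain
\begin{equation}\label{E4.1}
\psi(x)=\alpha(x)^u\ \text{ in }\wh{L^*},\qquad
\partial\psi(x)/\psi(x)=u\,\delta(x).
\end{equation}

\subsection{The main proposition}\label{S4.2}

\begin{Prop}\label{P4.2}
Suppose that, for some derivation $\partial$ of $K$, the map
$\delta=\delta_\partial$ takes a value outside $K$. Then $\sigma$ is
induced by a unique place, and this place is non-constant.
\end{Prop}

\begin{proof}
Some $g\in G$ moves a value of $\delta$. By Lemma \ref{L2.3} with
$h=\sigma(g)$, there is an element $t\in\wt F^*$ which is regular for
$\delta$. Let $\pi$ be the function attached to $\delta$. Define
$\varphi:\wt F\To\wt K\cup\{\infty\}$ by $\varphi(0)=0$ and
$$\varphi(y)=\pi(y)\ \text{ if }\delta(y)\ne 0,\qquad
\varphi(y)=\pi(ty)/\pi(t)\ \text{ if }\delta(y)=0.$$

\emph{The map $\varphi$ is a place.} It is enough to prove this on $L'$
for every stable $L$ with $t\in L'$. We use the notation of Section
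\ref{S3}. Let $\cF$ be the ultraproduct of the fields $L_n'$ with
respect to $\mathfrak U$. It contains $L'$, and $G_L$ acts on it
through $\sigma$. For $x=(x_n)\in\cF^*$, choose $a_n\in L_n^*$
representing $\alpha(x_n)$ modulo $p^n$-th powers, and set
$$\omega(x)=\lambda((a_n)_n)\in\cK^2.$$
By Proposition \ref{P3.2} and Lemma \ref{L4.1}, $\omega$ is a
well-defined homomorphism satisfying \eqref{E2.1}. For
$x\in L^{\prime*}$ we can take $a_n\in L^*$, and then
$\omega(x)=(0,\delta(x))$. So the function $\pi$ attached to $\omega$
extends the one attached to $\delta$ on $L'$, and $t$ is regular for
$\omega$. The element $z=(\zeta_n')_n$ has $\omega(z)=(1,0)$. Thus $z$
and $t$ are independent.

We claim that $z$ is regular. Otherwise $\pi(w)=0$ for one of the
elements $w=z^{\pm 1}$. Lemma \ref{L2.1} gives, by induction,
$\pi(w^it)=0$ for all $i\geqslant 1$. Applied to $w^it$ and $t^{-1}$,
it then gives $\pi(w^i)=0$. By \eqref{E2.2}, $\pi(w^j)=\infty$ for all
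$j<0$. On the other hand, $\chi(G_L)=1+p^m\Z_p$ contains the negative
integer $j=1-p^m$. If $\chi(g)=j$, then $1-w^j=\sigma(g)(1-w)$. Since
$\omega(1-w)=0$, Proposition \ref{P3.2}c) gives $\omega(1-w^j)=0$, that
is, $\pi(w^j)=0$. This contradiction proves the claim.

By Proposition \ref{P2.2}, $\pi$ extends to a place $\Pi$ of $\cF$.
Its restriction to $L'$ is $\varphi$, by the definition of $\varphi$.

\emph{The place $\varphi$ induces $\sigma$.} If $\delta(y)\ne 0$, then
$\varphi(\sigma(g)y)=g\varphi(y)$ by the equivariance of $\delta$. If
$\delta(y)=0$, write $y=(ty)/t$ and use that $\varphi(t)$ and
$\varphi(\sigma(g)t)$ are finite and non-zero.

\emph{Uniqueness.} Let $\psi$ be any place inducing $\sigma$, and let
$\delta(y)\ne 0$. If $\psi(y)=0$, then $\psi(1-y)=1$, so
$\delta(1-y)=0$ by \eqref{E4.1} and $\pi(y)=0$. If $\psi(y)=\infty$,
apply this to $1/y$. In the remaining case \eqref{E4.1} shows that
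$\partial\psi(y)\ne 0$, so that $\psi(y)\ne 1$. Then \eqref{E4.1} and
\eqref{E0.1} give
$$\delta(1-y)/\delta(y)=\psi(y)/(\psi(y)-1).$$
In all cases $\psi(y)=\pi(y)$. If $\delta(y)=0$, we get
$\psi(y)=\psi(ty)/\psi(t)=\varphi(y)$. So $\psi=\varphi$.

Finally, $\partial\varphi(t)\ne 0$ by \eqref{E4.1}, so $\varphi(t)$ is
not a constant.
\end{proof}

\subsection{Proof of Theorem \ref{T0.1}}\label{S4.3}

Let $S_0$ be a Sylow $p$-subgroup of $\Delta$. Then $S=\sigma(S_0)$ is
a Sylow $p$-subgroup of $\sigma(\Delta)$. When
$\chi'\circ\sigma=\chi$, the group $S$ fixes all $\zeta_n'$.

\emph{Suppose that {\rm b)} holds.} By Proposition \ref{P4.2}, both a)
and the uniqueness will follow if some $\delta_\partial$ takes a value
outside $K$. Assume that none does. We shall show that $S$ is abelian.

For $x\in\wt F^*$ and $h\in S$, the element $hx/x$ is then killed by
all $\delta_\partial$. By Proposition \ref{P1.2}b), its Kummer
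character vanishes on $\sigma(\Delta\cap G_L)$ for large $L$. This is
an open subgroup of $\sigma(\Delta)$.

Let $S_2\subset S_1$ be open subgroups of $S$ with $(S_1:S_2)=p$, and
let $E$ be the fixed field of $S_2$. For $x\in E^*$ and $h\in S_1$, the
Kummer character $S_2\to\Z_p(1)$ of $hx/x$ vanishes on an open
subgroup, so it is zero. Thus $S_1$ acts trivially on
$E^*/E^{*p^n}=\Hom(S_2,\mu_{p^n})$ for all $n$, and hence on
$S_2^{ab}$. As $S_1/S_2$ is cyclic, the closed commutator subgroups of
$S_1$ and $S_2$ coincide. Every open subgroup of $S$ is reached from
$S$ by finitely many steps of index $p$. So the commutator subgroup of
$S$ lies in every open subgroup, and $S$ is abelian. This contradicts
b).

\emph{Suppose that {\rm a)} holds.} The place $\varphi$ maps $\zeta_n'$
to a primitive $p^n$-th root of unity, so $\chi'\circ\sigma=\chi$.
Assume that $S$ is abelian. Let $t=\varphi(x)$ be any finite value
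which is not a constant, let $g\in S_0$, and choose $L$ Galois over $K$
with $x\in L'$. Since $S$ is abelian, $x$ and $\sigma(g)x$ have the
same Kummer character on $S\cap\sigma(G_L)$. By \eqref{E4.1}, the
Kummer character of $gt/t$ vanishes on $S_0\cap G_L$. This is a Sylow
$p$-subgroup of $\Delta\cap G_L$, so the character vanishes on
$\Delta\cap G_L$.

By Proposition \ref{P1.2}b), $g$ fixes $\partial t/t$ for every
$\partial$. The same argument shows that $g$ fixes $\partial t/(1+t)$.
By Proposition \ref{P1.2}a) we can choose $\partial$ with
$\partial t\ne 0$. Taking the quotient, we get $gt=t$.

Thus $S_0$ fixes all finite values of $\varphi$ which are not
constants. These include the $p$-power roots of $t$. So the Kummer
character of $t$ vanishes on $S_0\cap G_L$, and hence on
$\Delta\cap G_L$. By Proposition \ref{P1.2}, $t$ is a constant. This
contradiction proves b). \qed

\subsection{Proof of Theorem \ref{T0.2}}\label{S4.4}

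By Proposition \ref{P1.4}, $\chi'\circ\sigma=\chi$ on $G_M$ for some
finite Galois extension $M/K$. We apply Subsections \ref{S4.1} and
\ref{S4.2} to $\sigma|_{G_M}$, with $M$ as the ground field.

Choose a derivation $\partial$ of $M$ and $s\in M$ with
$\partial s\ne 0$. Choose $n$ with $\zeta_n\notin M$, and set $L=M_n$
and $b=1+\zeta_ns$. Then
$$\partial b/b=\partial s/(\zeta_n^{-1}+s)\notin M.$$
Since $\sigma$ is injective, $\alpha$ is bijective on
$L^{\prime*}/L^{\prime*p^r}$ for every $r$. So $\partial b/b$ is a
limit of values of $\delta_\partial$ on $L^{\prime*}$. As $M$ is closed
in $L$, one of these values lies outside $M$. By Proposition
\ref{P4.2}, $\sigma|_{G_M}$ is induced by a unique place $\varphi$, and
$\varphi$ is non-constant.

For $g\in G$, the place $g^{-1}\circ\varphi\circ\sigma(g)$ also induces
$\sigma|_{G_M}$, because $G_M$ is normal in $G$. So it equals
$\varphi$. Hence $\varphi$ induces $\sigma$, and it is the only place
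that does. \qed

\medskip
Applied to the identity map, Theorem \ref{T0.2} gives the following
fact.

\begin{Cor}\label{C4.3}
The only place $\wt K\To\wt K\cup\{\infty\}$ which commutes with $G$ is
the identity.
\end{Cor}

\section{Applications}\label{S5}

\subsection{Fields with the same Galois group}\label{S5.1}

Much stronger forms of the next lemma are known for absolute Galois
groups and their pro-$p$ quotients, cf.\ \cite[\S1]{MST}. We give a
direct proof.

\begin{Lem}\label{L5.1}
Every abelian closed normal subgroup $A$ of $G$ is trivial.
\end{Lem}

\begin{proof}
Let $g\in A$ and let $L/K$ be Galois. For a cocycle $c:G_L\to\Z_p(1)$,
define a cocycle $Tc$ by $Tc(h)=c(g^{-1}hg)-c(h)$. It vanishes on
$A\cap G_L$. We have $g^{-1}hg=ha_h$ with $a_h\in A\cap G_L$, so
$Tc(h)=\chi(h)c(a_h)$. Therefore $T^2=0$.

The element $g$ acts on $H^1(G_L,\Z_p(1))$ as $\chi(g)(1+T)$. This
group contains $U_L$, and the logarithm identifies $U_L\otimes\Q$ with
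$L$. So $(g-\chi(g))^2=0$ on $L$. Since $g$ fixes 1, we get
$\chi(g)=1$. Then $g$ is unipotent and of finite order on $L$, so it
acts trivially. As $L$ is arbitrary, $g=1$.
\end{proof}

The following proposition applies to all $p$-closed extensions, and so
includes a pro-$p$ form of the Galois characterisation.

\begin{Prop}\label{P5.2}
Let $\sigma:G\To G'$ be an isomorphism and let $\varphi$ be the place
which induces it. Let $F_0\subset K$ and $\wt F_0\subset\wt K$ be the
residue fields of $\varphi$ on $F$ and $\wt F$. Then:

{\rm a)} the valuation defined by $\varphi$ on $F$ has a unique
extension to $\wt F$, with the same value group;

{\rm b)} restriction gives an isomorphism $G\simeq\Gal(\wt F_0/F_0)$;

{\rm c)} $F_0$ is dense in $K$.
\end{Prop}

\begin{proof}
The valuation ring of $\varphi$ is stable under $G'$, so the extension
is unique. The residue characteristic is 0. By ramification theory
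\cite[Ch.~5]{EP}, $\wt F_0/F_0$ is Galois, and $G'$ maps onto its
Galois group with an abelian kernel, dual to the quotient of the two
value groups. This kernel is trivial by Lemma \ref{L5.1}. This proves
a) and b).

Let $K_0$ be the closure of $F_0$ in $K$, and set
$\wt K_0=K_0\wt F_0$. The extension $\wt F_0/F_0$ is $p$-closed. The
field $\wt F_0$ is dense in $\wt K_0$, and elements of $\wt K_0$ close
to 1 are $p$-th powers. So $\wt K_0/K_0$ is $p$-closed too. By b), the
restriction map $G\to\Gal(\wt K_0/K_0)$ is bijective.

Kummer theory now gives $K^*=K_0^*K^{*p}$. Hence $e(K/K_0)$ is prime to
$p$, and $k^*=k_0^*k^{*p}$, where $k_0$ is the residue field of $K_0$.
As $k$ is imperfect, so is $k_0$. We may therefore apply Theorem
\ref{T0.2} to $K_0$ and the inverse of the restriction map. It gives a
place $\wt K\To\wt K_0\cup\{\infty\}$ which commutes with $G$. By
Corollary \ref{C4.3} this place is the identity. So $\wt K_0=\wt K$ and
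$K_0=K$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{C0.3}}]
Suppose that $\Gamma_F\simeq\Gamma_K$. By Lemma \ref{L1.3}, this group
has $p$-cohomological dimension at least 2, so $\mathrm{char}\,F\ne p$.
Apply Proposition \ref{P5.2} to the separable closures. By a), the
valuation on $F$ is henselian and has divisible value group. The field
$\wt F_0$ is the algebraic closure of $F_0$ in $\bar K$, so b) shows
that $F_0$ is algebraically closed in $K$. By c), it is dense.

Conversely, for a henselian valuation with divisible value group and
residue field $F_0$ of characteristic 0, we have
$\Gamma_F=\Gamma_{F_0}$. A dense, relatively algebraically closed
subfield $F_0$ of $K$ is henselian with completion $K$. So
$\Gamma_{F_0}=\Gamma_K$.
\end{proof}

\subsection{Birational sections}\label{S5.2}

\begin{proof}[Proof of Corollary {\rm\ref{C0.4}}]
Let $\wt K\subset\wt F$ be the algebraic closures, or the maximal
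$p$-extensions. The section $s$ is injective, so it is induced by a
unique place $\varphi$. The restriction of $\varphi$ to $\wt K$
commutes with $G$, so it is the identity by Corollary \ref{C4.3}. Thus
the valuation of $\varphi$ is trivial on $\wt K$, has residue field
$\wt K$, and is fixed by $s(G)$. Conversely, any valuation with these
three properties defines a place inducing $s$. This gives uniqueness.

The restriction of $\varphi$ to $F$ is a $K$-place with values in
$K\cup\{\infty\}$. As $X$ is proper, it has a centre on $X$, which is a
$K$-rational point. On a smooth curve such places correspond
bijectively to the points of $X(K)$.
\end{proof}

\subsection{Local fields as targets}\label{S5.3}

\begin{proof}[Proof of Corollary {\rm\ref{C0.5}}]
Let $\varphi$ be the place given by Theorem \ref{T0.1} or Theorem
\ref{T0.2}, and let $v_F$, $v_K$ be the normalised valuations of $F$
and $K$. Let $w$ be the valuation of $F$ composed of $\varphi$ and
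$v_K$. Fix an integer $r>v_K(p)$.

Suppose that $w$ and $v_F$ are independent. By the approximation
theorem there is an $x\in F$ with $w(x)=w(p)$ which is so close to 1
for $v_F$ that it is an $r$-th power. Then $\varphi(x)$ is an $r$-th
power in $K^*$ of valuation $v_K(p)$, which is impossible.

So $w$ and $v_F$ are dependent. Since $v_F$ has rank 1, it is a
coarsening of $w$. The valuation of $\varphi$ on $F$ is also a
coarsening of $w$, and the coarsenings of $w$ are linearly ordered. The
residue characteristic of $\varphi$ is 0 and that of $v_F$ is positive.
So the valuation of $\varphi$ is strictly coarser than $v_F$, and hence
trivial. Thus $\varphi$ is an embedding and $w$ is equivalent to $v_F$.
If $\sigma$ is bijective, then $\varphi(F)$ is complete and, by
Proposition \ref{P5.2}, dense in $K$. So $\varphi(F)=K$.
\end{proof}

\subsection{Remarks on the hypotheses}\label{S5.4}

1) By \cite{JR} there are non-isomorphic finite extensions $E$ and $F$
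of $\Q_p$ with $\Gamma_E\simeq\Gamma_F$. Local class field theory shows
that they have the same degree and that the isomorphism respects the
cyclotomic characters. So Theorem \ref{T0.2} fails for perfect residue
fields.

2) With the same $E$ and $F$, let $K=E\{\{t\}\}$. The composite
$\Gamma_K\to\Gamma_E\simeq\Gamma_F$ respects the cyclotomic characters
and kills $\Delta$. It is not induced by any place. Indeed, by
Subsection \ref{S5.3} such a place would embed $F$ over $\Q_p$ into
$K$, and hence into $E$. So a condition on $\sigma(\Delta)$ is needed
to obtain a place at all.

3) The condition on cyclotomic characters in Theorem \ref{T0.1} does
not follow from the condition on $\sigma(\Delta)$. Let
$K=\Q_p(\zeta_1)\{\{t\}\}$ and $\wt K=K(p)$. Then $G$ maps onto the
maximal pro-$p$ quotient of $\Gamma_k$, which is free of infinite rank,
and the image of $\Delta$ contains a free factor of infinite rank. So
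for any non-abelian pro-$p$ group $G'$ there is a homomorphism $\sigma$
which kills the inertia subgroup and has $\sigma(\Delta)$ non-abelian.
Since $\chi$ is non-trivial on inertia, no place induces $\sigma$.

\end{document}
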